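\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\OS}{\widehat{\mathcal O}_n^S}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Holomorphic normalization of algebras of Cartan type\\ beyond Bruno's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be an $l$-dimensional algebra of diagonal linear vector fields on $\C^n$. Consider $l$ generically independent holomorphic vector fields whose formal normal forms are combinations of elements of $S$ with first integrals as coefficients. We prove that they can be normalized holomorphically, without the regular element and the freeness of the junior parts required in Stolovitch's theorem. We also replace the Bruno-type condition $(\omega(S))$ by a strictly weaker one, which takes the directions of the small divisors into account. In particular, Bruno's condition is not necessary for linearization in any dimension $n\geq3$. For one nonresonant field we prove a converse along lacunary sequences of small divisors. It gives a necessary and sufficient condition for linearization whenever two independent divisors are never exponentially small at the same scale.
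\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this article is the convergence of the transformations that bring a family of holomorphic vector fields to normal form near a common zero. Convergence theorems combine an algebraic hypothesis on the formal normal form with an arithmetic hypothesis on the eigenvalues. We weaken both, and then examine how far the new arithmetic hypothesis is necessary.

\subsection{Historical background}

Take first one field with linear part $s=\sum\lambda_ix_i\partial_i$, where $\partial_i=\partial/\partial x_i$. A nonlinear monomial $x^Qx_i\partial_i$ can be removed if $(Q,\lambda)\ne0$, at the price of a division by this number. Siegel \cite{Sie} showed how to control these small divisors. Bruno \cite{Bru} proved convergence under a weaker condition $(\omega)$ when the normal form is a multiple of $s$. Vey \cite{Vey} and Ito \cite{Ito} treated integrable Hamiltonian systems, and Stolovitch \cite{Sto00,Sto05} unified these results in the following setting.

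Let $\g$ be a commutative complex Lie algebra with basis $g_1,\dots,g_l$, and let $S(g)=\sum_i\lambda_i(g)x_i\partial_i$ be an injective morphism. Put $S_j=S(g_j)$, and let $\OS$ be the ring of formal first integrals of $S$. For $Q\in\R^n$ put $|Q|=\sum Q_i$, $\alpha_Q=\sum Q_i\lambda_i\in\g^*$ and $\|\alpha_Q\|=\max_j|\alpha_Q(g_j)|$. The exponents of nonlinear monomials form the set
$$\cN=\{Q\in\Z^n:\ |Q|\ge1,\ Q+e_i\in\N^n\text{ for some }i\},$$
which we divide into the shells $\cN_k=\{Q\in\cN:2^k\le|Q|<2^{k+1}\}$. Put $L(Q)=\log^+(1/\|\alpha_Q\|)$ if $\alpha_Q\neq0$, and $L(Q)=0$ otherwise. For $\cA\subset\cN$ put
$$\eps_k(\cA)=\max_{Q\in\cA\cap\cN_k}L(Q)/|Q|\qquad(\max\emptyset=0).$$
Condition $(\omega(S))$ asks that $\sum_k2^{-k}\max_{|Q|<2^k}L(Q)<\infty$. This is equivalent to $\sum_k\eps_k(\cN)<\infty$.

\begin{theo}[Stolovitch \cite{Sto05}]\label{old}
Assume $(\omega(S))$. Let $X_1,\dots,X_l$ be holomorphic vector fields commuting with $X_1$. Suppose that the linear part of $X_1$ lies in $S(\g)$ and has the same formal centralizer as $S$. Suppose that the formal normal forms of the $X_i$ lie in $\OS\otimes S(\g)$, and that their junior (lowest order) parts are free over $\OS$. Then the family has a holomorphic normalizing transformation.
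\end{theo}

Zung \cite{Zun} needs no arithmetic condition when the family has $n-l$ independent holomorphic first integrals. Without such integrals, the recent treatments \cite{RW,MP} still rest on conditions of Bruno type.

In dimension two, $(\omega)$ is necessary for all fields with a given nonresonant linear part to be linearizable, by the work of Yoccoz \cite{Yoc} and P\'erez-Marco and Yoccoz \cite{PMY}. The optimal condition in higher dimension has remained unknown; see \cite[Remark 5.3]{Aba} for germs of maps and \cite{CLGMM} for flows on tori. The work closest to ours on this question is that of Argentieri and Corsi \cite{AC}, who linearize diffeomorphisms of the torus under a condition weaker than Bruno's. To our knowledge, the idea of measuring the loss of analyticity direction by direction is theirs. We have not compared their condition with those below.

\subsection{Main results}

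For a compact set $K\subset\R^n$, let $h_K(Q)=\max_{t\in K}(Q,t)$.

\begin{defi}
A set $\cA\subset\cN$ is {\bf admissible} if there are nonempty compact convex sets $K_0\supset K_1\supset\cdots$ in $\R^n$ such that
$$h_{K_{k+1}}(Q)\le h_{K_k}(Q)-L(Q)\qquad\text{for all }k\text{ and all }Q\in\cA\cap\cN_k.$$
We say that $S$ satisfies $(\kappa(S))$ if $\cN$ is admissible.
\end{defi}

The points of $K_k$ are logarithms of polyradii. Each small divisor cuts a cap off $K_k$, and the condition says that some initial set survives all the cuts. Bruno's sum adds up the depths of the caps as though they all had the same direction.

\begin{theo}\label{main}
Assume $(\kappa(S))$. Let $X_1,\dots,X_l$ be germs of holomorphic vector fields at $0\in\C^n$ with $X_1\wedge\dots\wedge X_l\not\equiv0$. If a formal diffeomorphism tangent to the identity brings every $X_i$ into $\OS\otimes S(\g)$, then so does a holomorphic one.
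\end{theo}

\begin{rem}
This contains Theorem \ref{old}. Indeed, $(\omega(S))$ implies $(\kappa(S))$ by Lemma \ref{adm}, and freeness of the junior parts implies $X_1\wedge\dots\wedge X_l\not\equiv0$. In Theorem \ref{main} all the linear parts may vanish and the junior parts may be dependent. In particular, Ziglin's lemma is no longer needed in the deduction of Ito's theorem given in \cite{Sto05}.
\end{rem}

\begin{rem}
The independence cannot be dropped. Take $n=l=2$, let $S(\g)$ consist of all diagonal fields, and let $X_1=X_2$ be a nonresonant saddle which is not linearizable.
\end{rem}

Now let $l=1$ and let $s=S_1$ be nonresonant, that is, $\alpha_Q\ne0$ for all $Q\in\cN$. Call $s$ {\bf rigid} if every holomorphic germ with linear part $s$ is holomorphically linearizable. Here we can use a still weaker condition, which corresponds to unbounded sets $K_k$.

\begin{defi}
A set $\cA\subset\cN$ is {\bf weakly admissible} if there are concave, positively homogeneous functions $0\le\psi_0\le\psi_1\le\cdots$ on $\R_+^n$, all bounded by $C|M|$ for one constant $C$, such that
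$$\psi_{k+1}(M)\ge\psi_k(M)+L(Q)\quad\text{whenever }Q\in\cA\cap\cN_k,\ M=Q+e_i\in\N^n.$$
A sequence $(Q^j)$ in $\cN$ is {\bf lacunary} if $|Q^{j+1}|\ge2|Q^j|$ and $L(Q^{j+1})\ge2L(Q^j)$. An {\bf interior cone} is a closed cone contained in $(0,\infty)^n\cup\{0\}$.
\end{defi}

\begin{theo}\label{conv}
Let $s$ be nonresonant.
\begin{enumerate}
\item[(a)] If $\cN$ is weakly admissible, then $s$ is rigid.
\item[(b)] If $s$ is rigid and $(Q^j)$ is lacunary, then the set of multiples $mQ^j$ lying in $\cN$ is weakly admissible. If the $Q^j$ lie in an interior cone, then $\{Q^j\}$ is admissible.
\item[(c)] Suppose that for some $c>0$ and $0<\gamma<1$, all non-proportional $Q,Q'\in\cN$ satisfy
\begin{equation}\tag{H}
|\alpha_Q|+|\alpha_{Q'}|\ge c\exp\bigl(-(|Q|+|Q'|)^\gamma\bigr).
\end{equation}
Then $s$ is rigid if and only if $\cN$ is weakly admissible.
\end{enumerate}
\end{theo}

Hypothesis (H) allows individual divisors to be arbitrarily small. For $\lambda\in\R^3$ it holds as soon as $\|\lambda\times P\|\ge c\|P\|^{-\tau}$ for all $P\in\Z^3\setminus\{0\}$, as one sees by taking $P=Q\times Q'$.

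Let $d$ be the dimension of the real vector space $W=\{t\in\R^n:\alpha_t=0\}$. The next statement does not assume (H).

\begin{coro}\label{cor}
\begin{enumerate}
\item[(a)] If $s$ is rigid, then $\sum_k\eps_k(\Gamma\cap\cN)^{(d+1)/2}<\infty$ for every interior cone $\Gamma$. For real eigenvalues the exponent is $n/2$.
\item[(b)] If $n=3$ and the eigenvalues do not lie on one real line through $0$, then a nonresonant $s$ is rigid if and only if it satisfies $(\omega)$.
\item[(c)] For each $n\ge3$ there are a real nonresonant $s$ satisfying $(\kappa)$ and an interior cone $\Gamma$ such that $\sum_k\eps_k(\Gamma\cap\cN)^p=\infty$ for all $p<n/2$.
\item[(d)] For each $n\ge3$ there is a real rigid $s$ with $\limsup\eps_k(\cN)>0$.
\end{enumerate}
\end{coro}

By (c), Bruno's condition is not necessary for $n\geq 3$, and the exponent $n/2$ in (a) is sharp. Adjoining variables $x_i$ and fields $x_i\partial_i$ to this example shows that $(\kappa(S))$ is strictly weaker than $(\omega(S))$ for every $l\le n-2$.

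\begin{rem}
We do not obtain the optimal condition in full generality. By (d) and Lemma \ref{adm}(4), $(\kappa)$ itself is not necessary when the small divisors approach a face of the orthant. We do not know whether weak admissibility suffices in Theorem \ref{main}, nor whether (H) can be removed from Theorem \ref{conv}(c).
\end{rem}

\section{Notation}

\subsection{Norms}

The monomials $x^Q$ and $x^Qx_i\partial_i$ have {\bf degree} $|Q|$ and {\bf weight} $\alpha_Q$; thus linear fields have degree $0$. We write $Y=O(m)$ if all monomials of $Y$ have degree at least $m$, and $Y_\alpha$ for the part of weight $\alpha$. Vector fields are identified with maps, and $\Phi^*Y=(D\Phi)^{-1}Y\circ\Phi$.

For $t\in\R^n$ and Laurent series $f=\sum f_Qx^Q$ and $Y=\sum Y_{Q,i}x^Qx_i\partial_i$, put
$$|f|_t=\sum|f_Q|e^{(Q,t)},\qquad|Y|_t=\sum|Y_{Q,i}|e^{(Q,t)}.$$
The functions of finite norm form a Banach algebra. For $\delta\in\R$, $t+\delta$ means $t+(\delta,\dots,\delta)$. For $\delta\ge0$, termwise majorization gives
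\begin{align}
&|Y|_{t-\delta}\le e^{-m\delta}|Y|_t&&\text{if }Y=O(m),\label{shrink}\\
&|Y(f)|_t\le m|f|_t|Y|_t,\quad|DU\cdot Y|_t\le m|U|_t|Y|_t&&\text{if }\deg f,\deg U<m,\label{der}\\
&|Y\circ(\Id+U)|_t\le e^\delta|Y|_{t+\delta}&&\text{if }|U|_t\le\delta.\label{comp}
\end{align}
Here $f$ and $U$ are polynomials, and in \eqref{comp} $Y$ is a power series.

\subsection{Admissible sets}

\begin{lemm}\label{adm}
\begin{enumerate}
\item Admissibility and weak admissibility pass to subsets and to finite unions.
\item If $\sum\eps_k(\cA)<\infty$, then $\cA$ is admissible.
\item An admissible set is weakly admissible.
\item If $\cA$ is admissible, then $\sum\eps_k(\cA)^{(d+1)/2}<\infty$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) For unions, add the sets $K_k$ in the sense of Minkowski, or add the functions $\psi_k$.

(2) Take $K_k=\{(\tau,\dots,\tau):0\le\tau\le\sum_{j\ge k}\eps_j(\cA)\}$.

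(3) After a translation, $K_0\subset[-b,0]^n$. Take $\psi_k(M)=-h_{K_k}(M)+4b(1-2^{-k})|M|$.

(4) If $L(Q)>0$, then $Q$ is at bounded distance from $W$, so we may assume $d\geq1$. Let $\bar K_k$ be the orthogonal projection of $K_k$ on $W$, and let $B$ be the unit ball of $W$. In some unit direction, the support function drops by $\eta_k\geq\max(0,c\eps_k(\cA)-C2^{-k})$ from $\bar K_k$ to $\bar K_{k+1}$. Hence $(\bar K_k+B)\setminus(\bar K_{k+1}+B)$ contains an open cap of depth $\min(\eta_k,1)$ of a unit ball. Such a cap has volume at least $c\min(\eta_k,1)^{(d+1)/2}$, and these volumes have a finite sum.
\end{proof}

\section{Algebras of Cartan type}

Let $X=(X_1,\dots,X_l)$ be as in Theorem \ref{main}, with formal normal forms $\hat N_i=\sum_j\hat a_{ij}S_j$. Since the $X_i$ are independent, $\det(\hat a_{ij})\ne0$. Let $D_0$ be the lowest homogeneous part of this determinant, and put $\nu=1+\deg D_0$.

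\begin{defi}
The family is {\bf prepared to order} $m$ if it is brought into $\OS\otimes S(\g)$ by a formal diffeomorphism of the form $\Id+O(m)$.
\end{defi}

A polynomial change of coordinates prepares the family to any given order. If it is prepared to order $m$, we write $X_i=N_i+R_i$, where $R_i=O(m)$ and $N_i=\sum_ja_{ij}S_j$ has degree $<m$. The $a_{ij}$ are polynomial first integrals of $S$. We put $A=(a_{ij})$.

\begin{lemm}\label{formal}
Let $X$ be prepared to order $m>2\nu$, and put $m'=2m-2\nu$. There is a polynomial field $V=O(m)$, with no term of weight zero, such that for all $\alpha\ne0$
\begin{equation}\label{cohom}
R_{i,\alpha}=\sum_ja_{ij}\,\alpha(g_j)V_\alpha-\sum_jV_\alpha(a_{ij})S_j+O(2m).
\end{equation}
If $U$ is the part of $V$ of degree $<m'$, then $(\Id+U)^*X$ is prepared to order $m'$, with the same $D_0$.
\end{lemm}

\begin{proof}
Let $\hat\Phi=\Id+\hat V$ normalize $X$, with $\hat V=O(m)$. The map $\Sigma=\Id+\hat V_0$, built from the part of weight zero, preserves every $S_j$. So $\hat\Phi\circ\Sigma^{-1}=\Id+\hat V-\hat V_0+O(2m)$ also normalizes $X$, with the same $D_0$. We may therefore assume that the part $V$ of $\hat V$ of degree $<2m$ has no term of weight zero.

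The equation $X_i\circ\hat\Phi=D\hat\Phi\cdot\hat N_i$ gives $X_i-\hat N_i=[N_i,V]+O(2m)$. Taking the part of weight $\alpha$ gives \eqref{cohom}. Finally, $(\Id+U)^{-1}\circ\hat\Phi=\Id+O(m')$.
\end{proof}

\section{Newton's method: the cohomological equations}

We solve \eqref{cohom} by the nilpotency argument of \cite{Sto05}. Freeness of the junior parts is used there to double the order exactly. We accept instead a loss of $2\nu$ orders at each step. We also estimate each monomial of $U$ at the polyradius which suits it best.

\begin{prop}\label{est}
In Lemma \ref{formal}, let $K,K'\subset\R^n$ be nonempty compact sets with
$$h_{K'}(Q)\le h_K(Q)-2L(Q)\qquad(Q\in\cN,\ m\le|Q|<m').$$
Suppose that for each $t\in K$ the entries of $A$ have norm at most $C_0$, and that those of $A^{-1}$ are Laurent series $O(-\nu)$ of norm at most $\beta$, where $\beta\ge1$. Then
$$\sup_{t\in K'}|U|_t\le Cm^{n+1}\beta^2\sup_{t\in K}\max_i|R_i|_t,$$
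where $C$ depends only on $S$ and $C_0$.
\end{prop}

\begin{proof}
Fix $t\in K$ and a weight $\alpha\ne0$. Choose $j$ with $|\alpha(g_j)|=\|\alpha\|$, and put $z=\alpha(g_j)$. With $A^{-1}=(b_{ji})$, define
$$F=\sum_ib_{ji}R_{i,\alpha},\qquad E(Y)=\sum_{i,p}b_{ji}\,Y(a_{ip})\,S_p.$$
Equation \eqref{cohom} gives $F=(z-E)V_\alpha+O(2m-\nu)$. The operator $E$ is linear over functions and annihilates every $S_p$, so $E^2=0$. It lowers degrees by at most $\nu$, and its norm is at most $Cm\beta$ by \eqref{der}. Applying $z+E$, we get
$$z^2V_\alpha=zF+E(F)+O(m').$$
Let $u_Q=\sum_i|U_{Q,i}|$. For each $Q$ of weight $\alpha$ it follows that
$$u_Qe^{(Q,t)}\le Cm\beta^2e^{2L(Q)}\max_i|R_i|_t.$$
Choose $t\in K$ with $(Q,t)=h_K(Q)$. Then $u_Qe^{h_{K'}(Q)}\le Cm\beta^2\sup_K\max_i|R_i|_t$. It remains to sum over at most $Cm^n$ exponents $Q$.
\end{proof}

\section{The induction}

Let $(K_k)$ be given by $(\kappa(S))$. Put $m_k=2^k+2\nu$, so that $m_{k+1}=2m_k-2\nu$, and put $K'_k=2K_k+2K_{k+1}$. These sets decrease. If $2^k\ge\nu$, every $Q\in\cN$ with $m_k\le|Q|<m_{k+1}$ lies in $\cN_k\cup\cN_{k+1}$. Hence
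\begin{equation}\label{drop}
h_{K'_{k+1}}(Q)\le h_{K'_k}(Q)-2L(Q)\qquad(m_k\le|Q|<m_{k+1}).
\end{equation}

Next we use Ito's asymmetric polydiscs, as in \cite{Sto05}. Choose $w\in\R^n$ such that $(\cdot,w)$ has a unique maximum $T$ on the support of $D_0$, and let $cx^T$ be the corresponding term. Translating all the $K'_k$ by a large multiple of $w$ preserves \eqref{drop} and ensures that
\begin{equation}\label{dom}
|D_0/(cx^T)-1|_{t-\sigma}\le1/4\qquad(t\in K'_0,\ \sigma\in\R).
\end{equation}

We shall choose first a large integer $k_0$ and then a large $\tau\ge1$. The constants $C$ below depend on neither. Put
$$\eta=e^{-3\nu\tau},\quad\delta_k=\tau2^{-k/2},\quad\tau_k=\tau+\sum_{k_0\le j<k}\delta_j,\quad\cT_k=K'_k-\tau_k.$$
For $k_0\geq4$ we have $\tau_k\le2\tau$. Moreover $\cT_{k+1}+\delta_k\subset\cT_k$.

Let $X^{k_0}$ be the family prepared to order $m_{k_0}$ by a polynomial change of coordinates. Let $N^0_i$ and $A^0$ be the corresponding fields and matrix. For $\tau$ large, uniformly for $t\in K'_0-[\tau,2\tau]$, we have
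\begin{equation}\label{start}
|A^0|_t\le C,\qquad\Bigl|\frac{\det A^0}{cx^T}-1\Bigr|_t\le\frac13,\qquad|X_i^{k_0}-N_i^0|_t\le\frac\eta2.
\end{equation}
The first bound holds because $A^0(0)$ does not depend on $k_0$. The second follows from \eqref{dom}, and the third from $m_{k_0}>3\nu$.

\begin{prop}\label{ind}
For suitable $k_0$ and $\tau$ the following holds for all $k\ge k_0$. Let $X^k$ be prepared to order $m_k$, with
\begin{equation}\label{hyp}
|X_i^k-N_i^0|_t\le(1-2^{-k})\eta\qquad(t\in\cT_k).
\end{equation}
Let $U$ be given by Lemma \ref{formal}, and let $\Phi_k=\Id+U$. Then $|U|_t\le2^{-3k}$ on $\cT_{k+1}$, and $X^{k+1}=\Phi_k^*X^k$ satisfies \eqref{hyp} at rank $k+1$.
\end{prop}

\begin{proof}
Write $m=m_k$ and $X_i^k=N_i+R_i$. The series $N_i-N_i^0$ and $R_i$ have no monomial in common, so both have norm at most $\eta$ on $\cT_k$. As the $S_j$ are linearly independent, $|A-A^0|_t\le C\eta$ on $\cT_k$, and hence on $K=\cT_k-\delta_k$.

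On $K$ we have $|cx^T|_t\ge e^{-2\nu\tau}/C$. For $\tau$ large, \eqref{start} therefore gives $\det A=cx^T(1+r)$, with $r=O(0)$ and $|r|_t\le1/2$. By the geometric series, the entries of $A^{-1}$ are $O(-\nu)$ and have norm at most $Ce^{2\nu\tau}$. Also $|R_i|_t\le e^{-m\delta_k}$ on $K$, by \eqref{shrink}.

By \eqref{drop}, Proposition \ref{est} applies with $K'=\cT_{k+1}$. It gives
$$\theta:=\sup_{\cT_{k+1}}|U|_t\le C2^{(n+1)k}\exp\bigl(\tau(4\nu-2^{k/2})\bigr)\le2^{-3k}\eta.$$
The last inequality holds for all $k\ge k_0$ and $\tau\ge1$ once $k_0$ is large.

Let $Y=X_i^k$, $t\in\cT_{k+1}$ and $\delta=2^{-k/2}\le\delta_k$. Then $|Y|_{t+\delta}\le C$. By \eqref{comp} and the Schwarz lemma, applied to $z\mapsto Y\circ(\Id+zU)$ on the disc $|z|\le\delta/\theta$, we get $|Y\circ\Phi_k-Y|_t\le C\theta/\delta$. Now
$$\Phi_k^*Y-Y=(I+DU)^{-1}\bigl(Y\circ\Phi_k-Y-DU\cdot Y\bigr),$$
and $DU$ acts with norm at most $2m\theta\le1/2$ by \eqref{der}. Hence $|\Phi_k^*Y-Y|_t\le C2^k\theta\le2^{-k-1}\eta$.
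\end{proof}

\section{Proof of the main theorem}

By \eqref{start}, Proposition \ref{ind} can be applied for all $k\ge k_0$. By compactness there is a point $t_*\in\bigcap K'_k$. Let $P_k$ be the polydisc of polyradius $\exp(t_*-\tau_k)$. Since $2^{-3k}\le\delta_k$, we have $\Phi_k(P_{k+1})\subset P_k$.

The maps $\Psi_k=\Phi_{k_0}\circ\dots\circ\Phi_k$ are thus uniformly bounded on the polydisc of polyradius $\exp(t_*-2\tau)$. Their Taylor coefficients stabilize, because $\Phi_k=\Id+O(m_k)$. So they converge there to a holomorphic map $\Psi$ tangent to the identity. For every $k$, $\Psi^*X^{k_0}_i=X_i^k+O(m_k)$. Hence $\Psi^*X_i^{k_0}\in\OS\otimes S(\g)$, which proves Theorem \ref{main}.\qed

\section{The case of one nonresonant field}

In this section we prove Theorem \ref{conv}.

\subsection{Sufficiency}

We use the majorant method of Siegel \cite{Sie}, including his observation that the difference of two small divisors is a small divisor.

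Expand the recursion for the linearizing map. The coefficient of $x^M$ becomes a sum of at most $C^{|M|}$ terms, indexed by planar rooted trees. All vertices have labels in $\{1,\dots,n\}$, there are $M_i$ leaves with label $i$, and each internal vertex has at least two children. For a set $F$ of leaves, let $M_F\in\N^n$ count its labels. An internal vertex $v$ with label $i$ and set of leaves $F_v$ carries the exponent $Q_v=M_{F_v}-e_i\in\cN$. The term of the tree is bounded by $C^{|M|}\exp\sum_vL(Q_v)$. It therefore suffices to fix a label $i$ and to bound $\sum L(Q_v)$, over the internal vertices with this label, by $C|M|$.

The functions $\psi_k$ are superadditive and increasing in each variable. Let $\mathcal F$ be a family of sets of leaves, any two of which are nested or disjoint. Let $k(F)\in\N$ be strictly increasing for inclusion. Then
\begin{equation}\label{lam}
\sum_{F\in\mathcal F}(\psi_{k(F)+1}-\psi_{k(F)})(M_F)\le C|M|.
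\end{equation}
Indeed, by induction on $F$, the sum over the members contained in $F$ is at most $\psi_{k(F)+1}(M_F)$.

Say that $v$ has level $k$ if $Q_v\in\cN_k$. Two vertices of level $k$ lying below a third vertex of level $k$ cannot have disjoint sets of leaves. So the vertices of label $i$ and level $k$ form chains with disjoint sets of leaves. Rank the vertices of each chain by $L(Q_v)$, breaking ties arbitrarily. The vertices of highest rank, one in each chain, contribute at most $C|M|$ by \eqref{lam}.

For any other vertex $v$, consider the nearest vertex of higher rank on each side in the chain; at least one exists. Let $v'$ be one of them for which the symmetric difference $D_v$ of $F_v$ and $F_{v'}$ is smallest. Then $M_{D_v}=\pm(Q_v-Q_{v'})$, so
$$L(M_{D_v})\ge L(Q_v)-\log2.$$

We claim that the sets $D_v$ are nested or disjoint, and that $D_u\subset D_v$ with $u\ne v$ implies $\#D_u\le\#D_v/2$. In one chain, the vertices strictly between $v$ and $v'$ have lower rank than both, so two such intervals cannot cross. If $D_u\subset D_v$, then $u$ lies strictly between $v$ and $v'$. Both candidates for $u'$ then lie in this interval, and we chose the better one. Next, let $u$ belong to a chain of lower level, with top vertex $w$. Then $F_w$ is contained in $D_v$ or disjoint from it, and $\#D_u\le\#F_w/2$. This proves the claim.

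Let $P=M_{D_v}\in\cN_k$, and let $P_j$ be its largest coordinate. Since $P+e_j\le(1+n/|P|)P$, each $\psi_r(P+e_j)$ differs from $\psi_r(P)$ by a bounded amount. Thus $(\psi_{k+1}-\psi_k)(P)\ge L(P)-C$. There are fewer than $|M|$ internal vertices, so \eqref{lam} applied to the $D_v$ proves (a).\qed

\subsection{A gluing construction}

The converse follows the strategy of Yoccoz \cite{Yoc}: a perturbation defined on a small domain is conjugated to one defined on a larger domain. We glue along a sectorial conjugacy, in the spirit of Martinet and Ramis \cite{MR}. We then use a quantitative form of the splitting lemma of Cartan and Forstneri\v c \cite{For}, which we prove. The only result we quote is H\"ormander's theorem \cite[Theorem 2.2.3]{Hor}: on a bounded pseudoconvex domain, every $\bar\partial$-closed $(0,1)$-form $f$ in $L^2$ equals $\bar\partial v$ with $\|v\|_{L^2}\le C\|f\|_{L^2}$, where $C$ depends only on the diameter and the dimension.

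From now on $\|\cdot\|$ is the supremum norm on the domain of definition, and $P(\varrho)$ is the polydisc with all radii $\varrho$. A {\bf polyhedron} is a domain in $P(1)$ defined by finitely many inequalities $|x^N|<c$, with $N\in\N^n$. It is pseudoconvex. It is {\bf $\rho$-thick} if it is a union of polydiscs centred at $0$ whose radii are all at least $\rho$.

Fix $Q\in\cN$, and put $q=|Q|$, $\delta=1/q$, $\alpha=\alpha_Q$ and $a=|\alpha|<1$. In case I, $Q\in\N^n$ and we put $M=Q$. In case II, $Q_i=-1$ and we put $M=Q+e_i$. Given a polyhedron $\Omega$, define
$$\xi=\frac{x^M}{a^{1/2}\sup_\Omega|x^M|},\qquad\Omega^\flat=\Omega\cap\{|\xi|<20\},$$
$$Z=s+\frac\alpha q\,\xi\sum_px_p\partial_p\quad\text{(case I)},\qquad Z=s+\alpha\xi\,\partial_i\quad\text{(case II)}.$$
Then $\|Z-s\|\le a^{1/2}$ on $\Omega$, and $(r\Omega)^\flat=r\Omega^\flat$.

If $\Omega$ is $\rho$-thick, then $\Omega^\flat$ is $\rho a^{1/2}$-thick. To see this, let $x\in\Omega^\flat$ lie in a polydisc of $\Omega$ with radii $r_p\ge\rho$. If $|x_p|<a^{1/2}r_p$ for some $p$ with $M_p\ge1$, replace this $r_p$ by $a^{1/2}r_p$. Otherwise, replace each $r_p$ with $M_p\ge1$ by a number slightly larger than $|x_p|$.

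\begin{prop}\label{glue}
There are $\Lambda\ge2$ and $q_0$, depending only on $s$, with the following property. Let $q_0\le q\le1/a$, and let $\Omega$ be an $a$-thick polyhedron. Let $X'=s+O(q+1)$ be holomorphic on $\Omega^\flat$, with $\|X'-s\|\le a^\Lambda$. Then there are
\begin{itemize}
\item a holomorphic field $X=Z+O(q+1)$ on $e^{-7\delta}\Omega$, with $\|X-Z\|\le a^{1/2}$;
\item a holomorphic map $\Theta:V\to P(1)$, tangent to the identity at $0$, with $\Theta^*X'=X$.
\end{itemize}
The open neighbourhood $V$ of $0$ depends only on $Q$ and $\Omega$. It contains every polydisc $P(\varrho)\subset e^{-7\delta}\Omega$ on which $|\xi|\le\varrho/q$.
\end{prop}

\begin{proof}
The constants $C$ depend only on $s$, not on $\Lambda$. Powers of $q$ and constants are absorbed in factors $a^{-C}$. We write $X'=s+R$.

\medskip\noindent{\it Step 1: the model.}
We define a map $\varphi$, a function $w$ and a real function $\chi$. In case I,
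$$\varphi(x)=(1+\xi)^{-1/q}x,\qquad w=\frac\xi{1+\xi},\qquad\chi=-16\operatorname{Re}\xi-6.$$
In case II, let $\pi(y)=\inf\{r>0:y\in r\Omega\}$, which is $a^{-1}$-Lipschitz by thickness, and put
$$\varphi(x)=x-\xi e_i,\qquad w=\frac\xi{x_i-\xi},\qquad\chi=\max\bigl(-3,\ 3+q\log\pi(\varphi(x))\bigr).$$
Direct computation gives $D\varphi\cdot Z=s\circ\varphi$ and $Z(w)=\alpha w$. For $0\le\sigma\le1$ put
$$D^\sigma=e^{-(6+\sigma)\delta}\Omega,\quad V_0^\sigma=D^\sigma\cap\{\chi<2-\sigma\},\quad V_1^\sigma=D^\sigma\cap\{\chi>\sigma-2\},$$
and $W^\sigma=V_0^\sigma\cap V_1^\sigma$. By thickness and Cauchy's estimates, $\chi$ is locally $a^{-C}$-Lipschitz on $D^0$. For $\sigma<\sigma'$, the $(\sigma'-\sigma)a^C$-neighbourhood of $V_b^{\sigma'}$ is therefore contained in $V_b^\sigma$ ($b=0,1$). We need three further facts.

(i) {\it The map $\varphi$ is injective on $V_0^0$ and sends it into $e^{-\delta}\Omega^\flat$. Its Jacobian has modulus at least $a^C$.} In case I, $\operatorname{Re}\xi>-1/2$ on $V_0^0$, so $|1+\xi|>1/2$ and $|\xi\circ\varphi|=|w|<1$. The inverse is $y\mapsto(1-\xi(y))^{-1/q}y$, and the Jacobian is $(1+\xi)^{-1-n/q}$. In case II, $\varphi$ is a shear, $\varphi(x)\in e^{-\delta}\Omega$ by the definition of $\chi$, and $|\xi\circ\varphi|=|x_i-\varphi_i|<2$. In both cases we conclude because $2<20e^{-\delta|M|}$.

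(ii) {\it On $W^0$ the principal logarithm $\zeta=\log(-w)$ is holomorphic, with $|\zeta|<1/a$ and $Z(\zeta)=\alpha$.} In case I, $-1/2<\operatorname{Re}\xi<-1/4$, so $1/3<|w|<1$ and $w\notin\R_+$. In case II, $\pi(x)<e^{-6\delta}$ and $\pi(\varphi(x))>e^{-5\delta}$. These two points differ only in the $i$-th coordinate, so $|\varphi_i|>e^\delta|x_i|$. Thus $|1+w|<e^{-\delta}$, and $|\zeta|\le\log q+C$.

(iii) {\it The set $V:=V_0^1$ contains the polydiscs of the statement, and also $t\Omega$ for $t=e^{-8\delta}a^{3/q}$.} On $t\Omega$ we have $|\xi|\le a^{5/2}$. So on all these sets $|\xi|<1/4$, which settles case I. In case II, $\pi\circ\varphi\le e^{-6\delta}$ on them.

\medskip\noindent{\it Step 2: a conjugacy on the overlap.}
Treat $\zeta$ as an independent variable in the disc $\Delta=\{|\zeta|<1/a\}$. We look for $\Psi(y,\zeta)=y+U(y,\zeta)$ with
\begin{equation}\label{ext}
(s-\lambda_p+\alpha\partial_\zeta)U_p=R_p(y+U),\qquad p=1,\dots,n.
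\end{equation}
We work in the Banach algebra $\mathcal B$ of series $\sum_{N\in\N^n}f_N(\zeta)y^N$, with $f_N$ holomorphic on $\Delta$, normed by $\sum\sup_\Delta|f_N|\,\sup_{e^{-\delta}\Omega^\flat}|y^N|$.

On the coefficient of $y^N$, the operator in \eqref{ext} acts as $\alpha(\partial_\zeta+\beta)$ for some $\beta\in\C$. Let $\zeta_0$ minimize $\operatorname{Re}(\beta\zeta)$ on $\bar\Delta$. Integration along segments gives a right inverse
$$f\mapsto\frac1\alpha\int_{\zeta_0}^\zeta e^{-\beta(\zeta-z)}f(z)\,dz.$$
The exponential has modulus at most $1$, so this inverse has norm at most $2a^{-2}$, whatever $\beta$ is. Thus no other small divisor enters.

Since $\Omega^\flat$ is $a^{3/2}$-thick, Cauchy's estimates give $\|\partial^JR_p/J!\|_{\mathcal B}\le a^{\Lambda-C-C|J|}$ for all $J\in\N^n$. Expand $R_p(y+U)$ in powers of $U$. For $\Lambda$ large, the contraction principle gives a solution of \eqref{ext} with $\|U\|_{\mathcal B}\le a^{\Lambda-C}$.

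By (ii) and \eqref{ext}, the map $F(x)=\Psi(\varphi(x),\zeta(x))$ satisfies $DF\cdot Z=X'\circ F$ on $W^0$. Put $Z'=\varphi^*X'$ on $V_0^0$; then $Z'=Z+O(q+1)$. By (i), Cauchy's estimates and the inverse function theorem, $\|Z'-Z\|\le a^{\Lambda-C}$ on $V_0^{1/8}$. For the same reasons $G=\varphi^{-1}\circ F$ is defined on $W^{1/4}$, where
$$G^*Z'=Z,\qquad\|G-\Id\|\le a^{\Lambda-C}.$$

\medskip\noindent{\it Step 3: splitting.}
Let $\gamma$ be a bounded holomorphic map on $W^\sigma$, and let $\sigma<\sigma'\leq1$. We claim that $\gamma=U_0-U_1$ on $W^{\sigma'}$, with $U_b$ holomorphic on $V_b^{\sigma'}$, and
$$U_0=O(q+1),\qquad\|U_b\|\le a^{-C}(\sigma'-\sigma)^{-C}\|\gamma\|.$$

Let $\theta$ be a smooth function of $\chi$, equal to $1$ for $\chi\le-1/2$ and to $0$ for $\chi\ge1/2$. Extend $(1-\theta)\gamma$ by zero to $V_0^\sigma$, and $-\theta\gamma$ by zero to $V_1^\sigma$. Their $\bar\partial$-derivatives agree on $W^\sigma$ and define a closed form on $D^\sigma$, bounded by $a^{-C}\|\gamma\|$. Subtract H\"ormander's solution from both maps. This makes them holomorphic, and the mean value inequality gives the required bound on $V_b^{\sigma'}$.

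Finally, subtract from both maps the Taylor polynomial of ordinary degree $q+1$ of the first. By (iii), each of its homogeneous parts is bounded on $\Omega$ by $t^{-q-1}\le a^{-C}$ times the norm of that map. This proves the claim.

Apply the claim to $\gamma=G-\Id$, and put $G_1=(\Id+U_0)^{-1}\circ G\circ(\Id+U_1)$. With $\sigma''=2\sigma'-\sigma$, Cauchy's estimates give
$$\|G_1-\Id\|\le a^{-C}(\sigma'-\sigma)^{-C}\|G-\Id\|^2\quad\text{on }W^{\sigma''}.$$
Iterate, letting $\sigma$ increase from $1/4$ to $3/4$ by geometrically decreasing steps. The errors satisfy $\epsilon_{r+1}\le a^{-C}2^{Cr}\epsilon_r^2$, so the scheme converges if $\Lambda$ is large. The compositions of the successive maps $\Id+U_b$ converge to maps $\Phi_b$ on $V_b^{3/4}$, with
$$\|\Phi_b-\Id\|\le a^{\Lambda-C},\qquad\Phi_0=\Id+O(q+1),\qquad G\circ\Phi_1=\Phi_0\ \text{ on }W^{3/4}.$$

The fields $\Phi_0^*Z'$ on $V_0^1$ and $\Phi_1^*Z$ on $V_1^1$ therefore agree on $W^1$. They define a field $X=Z+O(q+1)$ on $D^1=e^{-7\delta}\Omega$, with $\|X-Z\|\le a^{\Lambda-C}\le a^{1/2}$. We take $\Theta=\varphi\circ\Phi_0$.
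\end{proof}

\subsection{Necessity}

Let $s$ be rigid and $(Q^j)$ lacunary. Write $q_j=|Q^j|$, $L_j=L(Q^j)$ and $a_j=|\alpha_{Q^j}|$. By Lemma \ref{adm} we may discard finitely many terms, as well as those with $L_j\le q_j^{1/2}$. We may also split the sequence into finitely many subsequences. So we assume that it is infinite, that $q_1$ is large, that $q_j\le1/a_j$, and that $L_{j+1}\ge4\Lambda L_j$.

Let $\Omega_1=P(1)$, and let $\Omega_{j+1}=\Omega_j^\flat$ be formed with $Q^j$. Then $\Omega_j$ is $a_j^{1/8}$-thick, since $\sum_{i<j}L_i/2\le L_j/8$.

\begin{lemm}
The $\Omega_j$ contain a common polydisc $P(\rho)$.
\end{lemm}

\begin{proof}
Put $r_j=\exp(-7\sum_{i\ge j}1/q_i)\ge1/2$. Let $\xi_j$, $Z_j$ and $V_j$ be attached to $Q^j$ and $r_{j+1}\Omega_j$. Start from the field $s$ on $r_J\Omega_J$, and apply Proposition \ref{glue} for $j=J-1,\dots,1$. This is possible because $2a_{j+1}^{1/2}\le a_j^\Lambda$ and $q_{j+1}>q_j$. Let $J\to\infty$ along a subsequence. By Montel's theorem we obtain, for all $j$, fields $X_j=Z_j+O(q_j+1)$ on $r_j\Omega_j$, and maps $\Theta_j$ on $V_j$, bounded by $1$, with $\Theta_j^*X_{j+1}=X_j$ near $0$.

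Let $H_j$ be the unique formal map tangent to the identity with $H_j^*X_j=s$. Then $H_{j+1}=\Theta_j\circ H_j$. Also $H_j=\Id+(Z_j-s)/\alpha_{Q^j}+O(q_j+1)$. Since $s$ is rigid, $H_1$ converges.

We construct radii $\rho_j$ such that $P(\rho_j)\subset r_j\Omega_j$ and $H_j$ is holomorphic and bounded by $1$ on $P(\rho_j)$. Any small $\rho_1$ will do. Given $\rho_j$, write $q=q_j$ and define
$$\mu^{q-1}=\frac{\rho_j^2}{3q^2},\qquad\rho_{j+1}=\mu\rho_j,\qquad\varrho=(1+1/q)\rho_{j+1}\le\rho_j.$$
Cauchy's estimate for the term of degree $q$ of $H_j$ gives $|\xi_j|\le q/\rho_j$ on $P(\rho_j)$. Hence $|\xi_j|\le e\mu^qq/\rho_j\le\varrho/q$ on $P(\varrho)$. Thus $P(\varrho)\subset V_j$ and $P(\rho_{j+1})\subset r_{j+1}\Omega_{j+1}$.

By the Schwarz lemma, $\|H_j-\Id\|\le2\mu^{q+1}\le\rho_{j+1}/q$ on $P(\rho_{j+1})$. So $H_j$ maps this polydisc into $P(\varrho)$, and $H_{j+1}=\Theta_j\circ H_j$ is holomorphic and bounded by $1$ on it. Finally,
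$$\log\frac1{\rho_{j+1}}=\Bigl(1+\frac2{q_j-1}\Bigr)\log\frac1{\rho_j}+\frac{\log(3q_j^2)}{q_j-1},$$
and this sequence is bounded because the $q_j$ grow geometrically.
\end{proof}

Put $\phi_j(M)=-\log\sup_{\Omega_j}|x^M|$ for $M\in\R_+^n$. These functions are nonnegative, concave and homogeneous. They increase with $j$ and are bounded by $|M|\log(1/\rho)$. If $M=mQ^j+e_i\in\N^n$ with $m\geq1$, then
\begin{equation}\label{gain}
\phi_{j+1}(M)-\phi_j(M)\ge m(L_j/2-\log20)-L_j/8\ge mL_j/4.
\end{equation}
In case II we have $m=1$, and this follows from the definition of $\Omega_{j+1}$. In case I we also use thickness, which gives $\phi_j(M)\le m\phi_j(Q^j)+L_j/8$.

Let $Q^j\in\cN_{k_j}$. Put $\tilde\psi_k=\phi_j$ for $k_{j-1}<k\le k_j$, with $k_0=-\infty$, and put $\psi_k=\sum_{r\ge0}2^{3-r}\tilde\psi_{k-r}$. If $mQ^j\in\cN_k$ with $k=k_j+r$, then $m\ge2^{r-1}$. So \eqref{gain} gives $(\psi_{k+1}-\psi_k)(M)\ge L_j\ge L(mQ^j)$. This is the first assertion of (b).

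Suppose now that the $Q^j$ lie in an interior cone, so that $Q^j_i\ge cq_j$ for all $i$. A point of $\bar\Omega_j$ maximizing $|x^{Q^j}|$ then has all its coordinates of modulus at least $\rho^{1/c}$. The compact convex sets
$$K^j=\{t\in[c^{-1}\log\rho,0]^n:\ e^t\in\bar\Omega_j\}$$
decrease and satisfy $h_{K^{j+1}}(Q^j)\le h_{K^j}(Q^j)-L_j/4$. The sets $4K^j$, indexed by shells as above, show that $\{Q^j\}$ is admissible. This proves (b).

For (c), choose $\gamma'\in(\gamma,1)$, and let $\cA=\{Q\in\cN:L(Q)>|Q|^{\gamma'}\}$. Its complement is admissible. Every element of $\cA$ is a multiple of a primitive element of $\cA$. Let $P,P'$ be distinct primitive elements of $\cA$, with $|P|\le|P'|$. By (H),
$$\min(L(P),L(P'))\le(2|P'|)^\gamma+C.$$
If $|P'|$ is large, the minimum is $L(P)$, and we get $L(P')\ge2L(P)$ and $|P'|\ge2|P|$. So the primitive elements form a lacunary sequence, apart from finitely many. Now (c) follows from (a), (b) and Lemma \ref{adm}.\qed

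\section{Applications}

We now prove Corollary \ref{cor}.

\subsection{A necessary condition on Bruno's sequence}

Let $s$ be rigid and put $p=(d+1)/2$. For each $i\ge0$, choose $P^i\in\Gamma\cap\cN$ of least degree with $2^i\le L(P^i)<2^{i+1}$, if there is one. Let $P^i\in\cN_{k(i)}$. Summing geometric series gives
$$\sum_k\eps_k(\Gamma\cap\cN)^p\le C+C\sum_i2^{p(i-k(i))}.$$
Retain $i$ if $k(i')>k(i)$ for all $i'>i$. If $i$ is not retained, the largest $i'$ with $k(i')\le k(i)$ is retained, and $2^{i-k(i)}\le2^{i-i'}2^{i'-k(i')}$. So the last sum is at most a constant times its retained part. The retained $P^i$, taken alternately, form two lacunary sequences. Their union is admissible by Theorem \ref{conv}(b), and Lemma \ref{adm}(4) proves (a).

For (b), only necessity has to be shown. Exponents with $L(Q)>0$ stay at bounded distance from $W$. If $W\cap\R_+^n=\{0\}$, there are finitely many of them. If $W$ is a line meeting the open orthant, all but finitely many lie in an interior cone, and (a) with $d=1$ is $(\omega)$. These two cases cover $n=2$, so we have recovered the theorem of \cite{PMY}.

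For $n=3$ and non-collinear eigenvalues, $W$ is a line. In the remaining case we may assume that $\lambda_1/\lambda_2<0$ and $\lambda_3\notin\R\lambda_1$. The divisors with $Q_3\ne0$ are then bounded below. Moreover $\lambda_1x_1\partial_1+\lambda_2x_2\partial_2$ is rigid, as one sees by adding $\lambda_3x_3\partial_3$ to its perturbations. So (b) follows from the case $n=2$.

\subsection{Rigid fields which violate Bruno's condition}

In this subsection $n\geq3$ and $\|\cdot\|$ is the Euclidean norm.

\begin{lemm}\label{constr}
Let $\eta_j\in(0,1]$ and $\theta^j\in[0,1/n]^{n-2}$ be given. There are $\lambda\in\R^n$ with rationally independent coordinates, primes $p_j$ growing as fast as we wish, and $Q^j\in\N^n$, such that:
\begin{enumerate}
\item $Q^j_n=p_j$, $\ p_j/n\le Q^j_{n-1}\le2p_j$, and $Q_i^j=\max(1,\lfloor p_j\theta_i^j\rfloor)$ for $i\le n-2$;
\item $\bigl|L(Q^j)-\eta_j|Q^j|\bigr|\le1$;
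\item $L(Q)\le2|Q|^{1/2}+1$ for all $Q\in\cN$, except for finitely many and except for multiples $mQ^j$ lying in shells below that of $Q^{j+1}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Call $\lambda$ Diophantine if $|(Q,\lambda)|\ge c\|Q\|^{-\tau}$ on $\Z^n\setminus\{0\}$ for some $c,\tau>0$. We construct Diophantine vectors $\lambda^j$, all very close to $(1,\dots,1,-1)$, starting from any such $\lambda^0$.

Given $\lambda^{j-1}$, take a large prime $p_j$. Define $Q^j$ by (1), choosing $Q^j_{n-1}$ so that $|(Q^j,\lambda^{j-1})|\le1$. This vector is primitive. Put $N=\|Q^j\|$ and $T_j=(\log N)^3$. The hyperplane $(Q^j,\lambda)=e^{-\eta_j|Q^j|}$ contains a ball $B$ of radius $1/N$ lying within distance $3/N$ of $\lambda^{j-1}$.

For $Q\notin\Z Q^j$, the gradient of $(Q,\cdot)$ along this hyperplane has norm at least $1/N$. So the proportion of $B$ on which $|(Q,\lambda)|<\epsilon$ is at most $CN^2\epsilon$. Hence almost every point of $B$ is Diophantine. Moreover, for $p_j$ large we can choose a Diophantine $\lambda^j\in B$ with
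$$|(Q,\lambda^j)|\ge e^{-\|Q\|^{1/2}}\qquad(\|Q\|>T_j,\ Q\notin\Z Q^j).$$
For $p_j$ large we also have $T_j>\|Q^{j-1}\|$ and, since $\lambda^{j-1}$ is Diophantine,
$$|(Q,\lambda^j-\lambda^{j-1})|\le2^{-j-2}|(Q,\lambda^{j-1})|\qquad(\|Q\|\le T_j).$$
The $\lambda^j$ converge to some $\lambda$, and $(Q,\lambda)/(Q,\lambda^j)\in[1/2,2]$ for $0<\|Q\|\le T_{j+1}$. Applying this in each range $T_j<\|Q\|\le T_{j+1}$ gives (2) and (3).
\end{proof}

By Lemma \ref{adm}, only the exceptional multiples in (3) matter for either kind of admissibility. Let $Q^j\in\cN_{k_j}$. Recall that $mQ^j\in\cN_{k_j+r}$ implies $m\ge2^{r-1}$.

\medskip\noindent{\it Proof of (c).}
For $b\ge1$ put $G=2^b$. Take a grid of $G^{n-2}$ points with mesh $1/(2nG)$ in $[1/(2n),1/n]^{n-2}$. A {\it sweep} lists these points once each, with $\eta=G^{-2}$. Let $(\theta^j,\eta_j)$ consist of $\lceil G^2/b^2\rceil$ sweeps for $b=1$, then for $b=2$, and so on. The $Q^j$ lie in an interior cone, and for $p<n/2$
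$$\sum_j\eta_j^p\ge\sum_b2^{b(n-2p)}/b^2=\infty.$$

It remains to verify $(\kappa)$. Put $u_j=Q^j/\|Q^j\|$. The exceptional multiples of $Q^j$ require successive parallel cuts in the direction $u_j$, of depths $2^{1-r}L(Q^j)/\|Q^j\|$, $r\geq0$. Their total depth is at most $C_1\eta_j$, and they all occur before the shell of $Q^{j+1}$. Two distinct directions of one sweep satisfy $1-(u_i,u_j)\ge c_1\eta$, if the primes are large enough.

Suppose that a sweep starts from the ball centred at $0$ of radius $R\ge C_1/c_1+C_1$. The segment $[0,Ru_j]$ is not affected by the cuts in the other directions of this sweep. So the cuts in the direction $u_j$ start from the level $R$ and end at a level at least $R-C_1\eta$. After the sweep, the remaining set contains the ball of radius $R-C_1\eta$, and we replace it by this ball. The total loss of radius is
$$C_1\sum_b\lceil4^b/b^2\rceil4^{-b}<\infty.$$
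A large enough initial ball therefore survives, which proves (c).

\medskip\noindent{\it Proof of (d).}
Take $\theta^j=0$ and $\eta_j=1$, and write $q_j=|Q^j|$. Then $Q^j_1=1$ and $\limsup\eps_k(\cN)\ge1$. Let $b_k=0$ for $k\le k_1$, and let $b_{k+1}=b_k+2^{2-r}q_j$ for $k=k_j+r<k_{j+1}$. Then $b_k\le16q_j$ for $k\le k_{j+1}$. Put
$$\psi_k(M)=\min(b_kM_1,\,32|M|).$$
Let $mQ^j\in\cN_k$ be an exceptional multiple, with $k=k_j+r$, and let $M=mQ^j+e_i$. Then $m\le M_1\le2m$, so $b_{k+1}M_1\le32|M|$. Hence
$$\psi_{k+1}(M)-\psi_k(M)\ge2^{2-r}q_jm\ge2q_j\ge L(mQ^j).$$
Thus $\cN$ is weakly admissible, and $s$ is rigid by Theorem \ref{conv}(a).\qed

\end{document}
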